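# Fermi liquids in three dimensions at exponentially small temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weakly interacting Fermi systems in every dimension, for every regular Fermi surface, at temperatures $T\ge e^{-c/|\lambda|}$. No convexity, non-nesting or counterterm is assumed. For curved Fermi surfaces in three dimensions we prove that the self-energy has uniformly bounded second derivatives, which is Salmhofer's criterion for a Fermi liquid. The proofs rest on a new inequality: the signed sum of all two-particle irreducible diagrams is bounded by the spanning-tree polynomial of the *squared* propagator. Hence the skeleton expansion converges whenever $|\lambda|\,\|G\|_2^2$ is small.

## 1. Introduction

### 1.1 Previous results

Feldman, Knörrer and Trubowitz [FKT] constructed a Fermi liquid at zero temperature in two dimensions, for strictly convex asymmetric Fermi curves. They point out two limitations. Their sector method fails in three dimensions. Also, their Hamiltonian contains a counterterm that they cannot remove nonperturbatively.

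Ordinary metals are expected to become superconducting. Salmhofer [S] therefore proposed to characterize Fermi liquids in the region $|\lambda|\log\beta\le c$, where $\beta=1/T$. We use his criterion in the form studied in [DR, DMR1, DMR2]: in that region the expansion should converge, and the self-energy and its first two derivatives should be uniformly bounded.

For extended Fermi surfaces, the best results I know of are the following.

* **Two dimensions.** Disertori and Rivasseau [DR] proved the criterion for a circular Fermi curve. Benfatto, Giuliani and Mastropietro [BGM] treated the Hubbard model with a convex Fermi curve, without counterterms. The half-filled square lattice is controlled for $|\lambda|\log^2\beta\le c$ [AMR].
* **Three dimensions.** Magnen and Rivasseau [MR] controlled a single scale. Disertori, Magnen and Rivasseau [DMR1, DMR2] summed the contributions that need no renormalization, for a spherical Fermi surface. They left the construction of the model and the criterion open.
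* **General dimension.** Convergence is known when $|\lambda|$ is smaller than a negative power of $\beta$ [PS]. Regularity and removal of the counterterm are known order by order, for convex surfaces [FST]. A recent Lee–Yang theorem [RMZT] gives analyticity for special models in an external field.

### 1.2 The model

Space is $\mathbb Z^d$ or $\mathbb R^d$, made periodic with side $L$. Let $e(\mathbf k)$ be a smooth real dispersion relation, which includes the chemical potential. On the lattice put $\chi\equiv1$. In the continuum let $\chi:\mathbb R^d\to[0,1]$ be a smooth, compactly supported ultraviolet cutoff, as in [FKT]. We assume:

**(H)** On $F=\{\mathbf k\in\operatorname{supp}\chi: e(\mathbf k)=0\}$ we have $\nabla e\ne0$, and $\chi=1$ near $F$.

Let $v$ be a real, even, compactly supported measure of finite total variation $\|v\|$. On the Fock space of the finitely many modes with $\chi(\mathbf k)>0$ and spin $\sigma\in\{\uparrow,\downarrow\}$, set $a_{\mathbf x\sigma}=L^{-d/2}\sum_{\mathbf k}\sqrt{\chi(\mathbf k)}e^{i\mathbf k\cdot\mathbf x}a_{\mathbf k\sigma}$ and
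$$H=\sum_{\mathbf k,\sigma}e(\mathbf k)a^*_{\mathbf k\sigma}a_{\mathbf k\sigma}+\lambda V,\qquad V=\frac12\sum_{\sigma,\sigma'}\int d\mathbf x\,v(d\mathbf y)\,a^*_{\mathbf x\sigma}a^*_{\mathbf x+\mathbf y,\sigma'}a_{\mathbf x+\mathbf y,\sigma'}a_{\mathbf x\sigma}.$$
On the lattice, spatial integrals are sums and $v=\delta_0$ gives the Hubbard model.

Put $\mathcal Z_L(\lambda)=\operatorname{Tr}e^{-\beta H}$. Write $x=(x_0,\mathbf x)$ and let $\psi,\bar\psi$ be the imaginary-time evolutions of $a,a^*$. The Schwinger functions are
$$S_{2m}=\langle \mathrm T\,\psi(x_1)\bar\psi(y_1)\cdots\psi(x_m)\bar\psi(y_m)\rangle,$$
with spins suppressed and normal ordering at equal times. We write $S_2=\delta_{\sigma\sigma'}G(x-y)$.

Kernels are antiperiodic in $x_0$, and their norms are taken over one period. We put $|x|=|x_0|+|\mathbf x|$, using periodic distances. Fourier transforms are $\hat G(k)=\int e^{ik_0x_0-i\mathbf k\cdot\mathbf x}G(x)\,dx$, with $k_0\in\frac\pi\beta(2\mathbb Z+1)$. The free propagator is $\hat G_0=\chi/(-ik_0+e)$.

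Throughout, $\beta\ge2$ and $\ell=\log\beta$. Positive constants $c,C$ may depend on $d,e,\chi,v$, but never on $\beta,L,\lambda$.

### 1.3 Results

**Theorem 1 (any dimension, any regular Fermi surface).** *Assume (H). There are $c,C>0$ such that the following holds, with*
$$\mathcal R=\{\lambda\in\mathbb C:\ |\operatorname{Re}\lambda|<c/\log\beta,\ |\operatorname{Im}\lambda|<c/\beta\}.$$

*(a) For $L\ge C\beta$, $\mathcal Z_L$ has no zero in $\mathcal R$. The function $(\beta L^d)^{-1}\log(\mathcal Z_L(\lambda)/\mathcal Z_L(0))$ and all Schwinger functions converge, as $L\to\infty$, to holomorphic functions on $\mathcal R$.*

*(b) For real $\lambda\in\mathcal R$, the infinite-volume propagator is*
$$\hat G(k)=\frac{\chi(\mathbf k)}{-ik_0+e(\mathbf k)+\chi(\mathbf k)\hat\Sigma(k)}.$$
*The self-energy extends to a $C^1$ function of real $k_0$ and $\mathbf k$, with $|\hat\Sigma|\le C|\lambda|$ and $|\nabla\hat\Sigma|\le C(|\lambda|+\lambda^2\ell^2)$. The function $E=e+\chi\hat\Sigma(0,\cdot)$ is real. Its zero set in $\operatorname{supp}\chi$, the interacting Fermi surface, is a $C^1$ hypersurface within $C|\lambda|$ of $F$.*

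*(c) Let $\lambda\in\mathcal R$, let $A$ and $B$ each be a product of two fields, and let $A(x)$ be the translate of $A$. Uniformly in $C\beta\le L\le\infty$,*
$$\int\big|\langle \mathrm T\,A(x)B\rangle-\langle \mathrm T\,A\rangle\langle \mathrm T\,B\rangle\big|\,dx\le C\log\beta .$$

Thus no pairing, spin or charge susceptibility diverges above $T=e^{-c/|\lambda|}$. The constants are locally uniform in the chemical potential, so this covers the half-filled cubic Hubbard model, whose Fermi surface is perfectly nested. Up to the value of $c$, this is the expected scale of the BCS and Néel temperatures.

**Theorem 2 (Fermi liquid).** *Assume also that $d\ge3$ and that $F$ has at least two nonzero principal curvatures at each point. After decreasing $c$, for real $\lambda\in\mathcal R$ the self-energy is $C^2$, and*
$$|\partial_{k_0}\hat\Sigma|\le C\lambda^2,\qquad|\nabla_{\mathbf k}\hat\Sigma|+|\nabla^2_{\mathbf k}\hat\Sigma|\le C|\lambda|,\qquad|\partial^2_{k_0}\hat\Sigma|+|\partial_{k_0}\nabla_{\mathbf k}\hat\Sigma|\le C\lambda^2\ell^2\le Cc^2 .$$
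*Where $\chi=1$, there is a real function $Z(\mathbf k)=1+O(\lambda^2)$ such that, uniformly in $k$,*
$$\hat G(k)=\frac{Z(\mathbf k)}{-ik_0+Z(\mathbf k)E(\mathbf k)}+O(\lambda^2\ell^2).$$

This includes three-dimensional jellium with a short-range interaction and an ultraviolet cutoff, and the cubic Hubbard model at low density.

Both theorems follow from a finite-dimensional inequality, Theorem 3. It implies that the Luttinger–Ward skeleton series converges whenever $|\lambda|\,\|v\|\,\|G\|_2^2$ is below an absolute constant. Since $\|G\|_2^2=O(\log\beta)$, this is the range we need. We also prove that the series converges to the physical answer, which is not automatic [KFG].

We make no claim about zero temperature, van Hove fillings, or derivatives of order above two.

**Origin of the method.** A two-particle irreducible vacuum graph is 4-edge-connected. By the Nash-Williams–Tutte theorem it contains two edge-disjoint spanning trees, so Cauchy–Schwarz bounds each graph using $L^2$ norms. The difficulty is to keep the fermionic cancellations between graphs.

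We remove one vertex at a time, as in the splitting-off operation of Lovász and Mader. Antisymmetry (the Fierz ambiguity) leaves a free $2\times2$ unitary matrix in this step. We choose it to cancel the first variation of the tree polynomial. This use of a potential is in the spirit of the barrier method of [MSS].

## 2. The tree bound

In this section all constants are absolute.

### 2.1 Statement

Let $W$ be a finite set of *vertices*, each with two *slots*. Let $M$ be any complex matrix indexed by the slots, with $2\times2$ blocks $M_{ij}$. Using Euclidean norms for vectors and blocks, put
$$w_{ij}=\|M_{ij}\|^2+\|M_{ji}\|^2\quad(i\ne j),\qquad w(A,A')=\sum_{i\in A,\,j\in A'}w_{ij},\qquad\tau_B=\sum_Tw^T .$$
Here $T$ runs over the trees with vertex set $B$, and $w^T=\prod_{ij\in T}w_{ij}$.

A permutation $\pi$ of the slots has *arcs* $h\to\pi(h)$. For $A\subset W$, let $\operatorname{out}(A)$ be the number of arcs leaving $A$. Then
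$$\operatorname{out}(A)=\operatorname{out}(W\setminus A),\qquad\operatorname{out}(A\cap A')+\operatorname{out}(A\cup A')\le\operatorname{out}(A)+\operatorname{out}(A').$$
The second property is submodularity. Call $\pi$ a *skeleton* if $\operatorname{out}(A)\ge2$ whenever $\emptyset\ne A\subsetneq W$. Define
$$\Phi_W(M)=\sum_{\pi\text{ skeleton}}\operatorname{sgn}\pi\prod_hM_{h,\pi(h)} .$$

A *marked permutation* has an ordered pair of distinct arcs $\alpha_1,\alpha_2$. Given matrices $u_1,u_2$, its weight is the signed product above, with $u_a$ replacing $M$ on $\alpha_a$. Let $m(A)$ count the marked arcs *inside* $A$, meaning that both ends lie in $A$. A marked permutation is *admissible* if
$$\operatorname{out}(A)+m(A)\ge2\quad\text{for all nonempty }A\subset W .$$

Let $\Gamma_W[u_1,u_2]$ be the total weight of the admissible marked permutations. Let $I_W[u_1,u_2]$ be the total weight of the marked skeletons. Both forms are symmetric and bilinear, and $I_W$ is the second derivative of $\Phi_W$. Matrices are always restricted to the vertex set in the subscript.

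Add a new vertex $y$, and route $\alpha_a$ through its $a$-th slot. This preserves the sign and turns admissible permutations bijectively into skeletons. Thus, for column vectors $p_a$ and row vectors $q_a$,
$$\Gamma_W[p_1q_1,p_2q_2]=\Phi_{W\cup y},\tag{1}$$
where slot $a$ of $y$ has column $p_a$ and row $q_a$. This expression is alternating in $(p_1,p_2)$ and in $(q_1,q_2)$.

**Theorem 3.** *There is an absolute constant $K$ such that, with $a_n=K^{n-1}n^{-6}$, for every $M$ and every set $B$ of $n\ge1$ vertices,*
$$|\Gamma_B[u_1,u_2]|\le a_n\,\tau_B\,\|u_1\|_{\rm tr}\|u_2\|_{\rm tr},\tag{$A_n$}$$
$$|I_B[u_1,u_2]|\le2a_n\,\tau_B\,\|u_1\|_{\rm tr}\|u_2\|_{\rm tr}.\tag{$B_n$}$$
*Here $\|\cdot\|_{\rm tr}$ is the trace norm.*

### 2.2 Two identities

For nonempty $S\subsetneq W$, define a matrix on the slots outside $S$ by
$$(J_Su)_{hh'}=I_S[M_{Sh'}M_{hS},\,u],$$
and put $J_\emptyset u=u$. The first identity below is the Bethe–Salpeter equation.

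**Lemma 4.** *We have*
$$I_W[u_1,u_2]=\sum_{S\subsetneq W}\Gamma_{W\setminus S}[J_Su_1,u_2].\tag2$$
*For any $o\in W$, we also have*
$$I_W[u_1,u_2]=\sum_{\substack{S_1,S_2\subset W\setminus o\\ S_1\cap S_2=\emptyset}}\Gamma_{W\setminus(S_1\cup S_2)}[J_{S_1}u_1,J_{S_2}u_2].\tag3$$

*Proof.* Let $\pi$ be admissible and $\emptyset\ne A\subsetneq W$. Admissibility for $A$ and its complement gives $\operatorname{out}(A)\ge1$. Call $A$ *tight* if equality holds. In that case one marked arc is inside $A$ and the other is inside its complement.

By submodularity, two tight sets containing $\alpha_1$ have a tight intersection. So if $\pi$ is not a skeleton, there is a smallest tight set $S_a(\pi)$ containing $\alpha_a$, for $a=1,2$. These two sets are disjoint, since $W\setminus S_1(\pi)$ is tight and contains $\alpha_2$.

*Claim.* For $\emptyset\ne S\subsetneq W$, the admissible $\pi$ with $S_1(\pi)=S$ have total weight $-\Gamma_{W\setminus S}[J_Su_1,u_2]$.

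Consider any marked $\pi$ with $\operatorname{out}(S)=1$, with $\alpha_1$ inside $S$ and $\alpha_2$ inside $W\setminus S$. Let $h\to k$ enter $S$ and let $k'\to h'$ leave it. Replace these arcs by new marked arcs $h\to h'$ and $k'\to k$. This is a bijection onto pairs of marked permutations, $\rho$ on $W\setminus S$ and $\sigma$ on $S$. It satisfies
$$\operatorname{sgn}\pi=-\operatorname{sgn}\rho\operatorname{sgn}\sigma,\qquad M_{hk}M_{k'h'}=(M_{Sh'}M_{hS})_{k'k}.$$
It therefore suffices to show that $\pi$ is admissible with $S_1(\pi)=S$ exactly when $\rho$ is admissible and $\sigma$ is a skeleton. For $A$ contained in one of the two parts,
$$\operatorname{out}_\pi(A)=\operatorname{out}_{\rho\text{ or }\sigma}(A)+\mathbf 1[\text{the new arc is inside }A].\tag4$$

Suppose $\pi$ is admissible and $S_1(\pi)=S$. By (4), $\rho$ is admissible. If $\emptyset\ne A\subsetneq S$, minimality gives $\operatorname{out}_\pi(A)\ge2$. The new arc is not inside both $A$ and $S\setminus A$, so (4) shows that $\sigma$ is a skeleton.

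Conversely, suppose $\rho$ is admissible and $\sigma$ is a skeleton. By (4), $\operatorname{out}_\pi(A)\ge2$ for $\emptyset\ne A\subsetneq S$, which gives minimality. We check admissibility in three cases.

* If $A\subset W\setminus S$, use (4).
* If $S\subset A\subsetneq W$, then $m(A)\ge1$, and the first case gives $\operatorname{out}(A)=\operatorname{out}(W\setminus A)\ge1$. The case $A=W$ is trivial.
* If $\emptyset\ne A\cap S\ne S$, submodularity gives $\operatorname{out}(A)\ge\operatorname{out}(A\cup S)+1$. Also $m(A)\ge m(A\cup S)-1$, so the second case applies.

This proves the claim, and (2) follows.

For (3), note that $S_1(\pi)$ and $S_2(\pi)$ cannot both contain $o$. Hence, for admissible $\pi$,
$$\mathbf 1[\pi\text{ is a skeleton}]=\prod_{a=1,2}\big(1-\mathbf 1[S_a(\pi)\text{ exists and omits }o]\big).$$
By (4), a proper subset of $W\setminus S_1(\pi)$ containing $\alpha_2$ is tight for $\pi$ exactly when it is tight for $\rho$. Expand the product. Apply the claim once to each linear term and twice to the last term. ∎

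### 2.3 Elementary estimates

Write $p_i$ for the part of a vector $p$ on the slots of vertex $i$. A rank-one matrix $pq$ on a vertex set $A$ is *dominated by $S$* if
$$\|p_i\|^2+\|q_i\|^2\le w(i,S)\quad\text{for all }i\in A.$$
A *branch* of a tree is a component obtained by deleting one edge. We write $\partial S$ for the set of tree edges leaving $S$.

**Lemma 5.**

*(i) Let $A\cap S=\emptyset$ and $|S|=s\ge1$, and assume $(B_s)$. On $A$, the matrix $J_Su$ equals $2a_s\tau_S\|u_{SS}\|_{\rm tr}$ times a sum of at most $2\min(s,|A|)$ rank-one matrices dominated by $S$.*

*(ii) In a tree with $n$ vertices, distinct branches of the same size $m\le n/2$ are disjoint.*

*(iii) In any tree, $\sum_S(2m)^{-|\partial S|}\le2$, where $S$ runs over the connected sets of size $m$ containing a given vertex.*

*Proof.* (i) Define $X$ by $I_S[pq,u]=qXp$. Then $J_Su=M_{AS}XM_{SA}$ and $\|X\|_{\rm op}\le2a_s\tau_S\|u_{SS}\|_{\rm tr}$. Replace $X$ by $PX$, where $P$ projects onto $(\ker M_{AS})^\perp$. This matrix has rank at most $2\min(s,|A|)$. Take its singular value decomposition, and note that $(M_{AS}f)(gM_{SA})$ is dominated by $S$ when $\|f\|,\|g\|\le1$.

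(ii) Two branches that meet and are not nested cover the tree, so their sizes add up to more than $n$.

(iii) Delete each edge independently with probability $\theta=1/(2m)$. The component of the given vertex equals $S$ with probability $(1-\theta)^{m-1}\theta^{|\partial S|}\ge\frac12\theta^{|\partial S|}$. ∎

### 2.4 Proof of Theorem 3

It suffices to treat $u_a=p_aq_a$ with four unit vectors. By continuity we may assume that all $w_{ij}>0$. Add a root vertex $o$ as in (1), so that
$$\Gamma_B[u_1,u_2]=\Phi_{B\cup o}=:\Phi .$$
Then $\nu_i=w_{oi}/4$ is a probability measure on $B$.

For $n=1$, both forms equal $\det(p_1,p_2)\det(q_1,q_2)$, and the bounds hold. Let $n\ge2$ and assume both bounds for smaller sets.

**Step 1: removing a vertex.** Fix $x\in B$ and put $W=(B\setminus x)\cup o$. For a $2\times2$ unitary $z$, let
$$u=M_{Wx}\,z\,M_{xW}.$$
This is a sum of two rank-one matrices dominated by $\{x\}$. By (1) and alternation, $\Gamma_W[u,u]=2(\det z)\Phi$. So (3) gives
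$$2(\det z)\,\Phi=I_W[u,u]-\mathcal E_x,\tag5$$
where $\mathcal E_x$ is the sum of the terms of (3) with $(S_1,S_2)\ne(\emptyset,\emptyset)$.

**Step 2: the main term.** Put $\Delta=w(x,B\setminus x)$ and $w^*_{ij}=w_{ij}+w_{ix}w_{xj}/\Delta$. The matrix-tree theorem, with a Schur complement at $x$, gives
$$\tau_B(w)=\Delta\,\tau_{B\setminus x}(w^*).$$

Let $t\in\mathbb C$ with $|t|^2=1/\Delta$. On $B\setminus x$, the weights of $M+tu$ satisfy
$$0\le w_{ij}(t)\le w^*_{ij}+2\operatorname{Re}\big(t\,l_{ij}(z)\big),$$
where each $l_{ij}$ is complex linear in $z$.

The polynomial $\tau$ is increasing on nonnegative weights. It is also log-concave there, being the determinant of a positive semidefinite matrix linear in the weights. Therefore
$$\tau_{B\setminus x}(w(t))\le\tau_{B\setminus x}(w^*)\,e^{2\operatorname{Re}(t\,l(z))},\qquad l(z)=\sum_{ij}l_{ij}(z)\,\frac{\partial\log\tau_{B\setminus x}}{\partial w_{ij}}(w^*).$$

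Every linear functional on $2\times2$ matrices vanishes at some unitary. Indeed, write $l(z)=\operatorname{tr}(UDU'z)$ with $U,U'$ unitary and $D$ diagonal, and take
$$z=U'^*\begin{pmatrix}0&1\\1&0\end{pmatrix}U^*.$$
Fix this $z$. Then $\tau_{B\setminus x}(w(t))\le\tau_B/\Delta$ on the whole circle $|t|^2=1/\Delta$.

In $M+tu$, each row and column of $o$, restricted to $B\setminus x$, has norm at most $2$. By $(A_{n-1})$,
$$|\Phi_W(M+tu)|\le16a_{n-1}\tau_B/\Delta.$$
Cauchy's estimate for the second derivative at $t=0$ yields
$$|I_W[u,u]|\le32a_{n-1}\tau_B\le CK^{-1}a_n\tau_B.\tag6$$

**Step 3: a single error term.** Fix $(x,S_1,S_2)$ with $(S_1,S_2)\ne(\emptyset,\emptyset)$. Let $R=B\setminus(\{x\}\cup S_1\cup S_2)$. Put $\hat S_a=S_a$ if $S_a\ne\emptyset$, and $\hat S_a=\{x\}$ otherwise. Set
$$m_0=|R|+1,\qquad m_a=|\hat S_a|,\qquad\theta_a=\frac1{2m_a}\quad(a=1,2).$$
The three sizes are less than $n$, and their sum is $n$ or $n+1$.

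We have $\|u_{S_aS_a}\|_{\rm tr}\le\frac12w(x,S_a)$. By Lemma 5(i), on $R\cup o$ the matrix $J_{S_a}u$ is $a_{m_a}\kappa_a$ times a sum of at most $2\min(m_0,m_a)$ rank-one matrices dominated by $\hat S_a$. Here $\kappa_a=\tau_{S_a}w(x,S_a)$ if $S_a\ne\emptyset$, and $\kappa_a=1$ otherwise.

Choose one rank-one matrix for each $a$. Multiply both of its vectors by $\sqrt{\theta_a}$, at a total cost $(\theta_1\theta_2)^{-1}$. By (1), the resulting value of $\Gamma_{R\cup o}$ is $\Phi_{R\cup y\cup o}$, where the new vertex has weights
$$w_{iy}\le\theta_1w(i,\hat S_1)+\theta_2w(i,\hat S_2),\qquad i\in R\cup o .$$
Apply $(A_{m_0})$ to $R\cup y$, with root $o$. By the arithmetic–geometric mean inequality, the product of the norms of the four vectors at $o$ is at most $\Lambda^2\le\Lambda$, where
$$\Lambda=\nu(R)+\theta_1\nu(\hat S_1)+\theta_2\nu(\hat S_2)\le1 .$$

Now expand $\kappa_1\kappa_2\tau_{R\cup y}$, using the bound on $w_{iy}$. Each tree $T$ on $B$ that is *compatible* with $(x,S_1,S_2)$ occurs once. Compatibility means that, in $T$:

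* each nonempty $S_a$ is connected and adjacent to $x$;
* every edge from $B\setminus R$ to $R$ starts in $\hat S_1\cup\hat S_2$.

Let $k_a$ be the number of edges between $\hat S_a$ and $R$. The error term is then bounded by
$$16\,m_1m_2\min(m_0,m_1)\min(m_0,m_2)\,a_{m_0}a_{m_1}a_{m_2}\sum_{T\text{ compatible}}w^T\,\Lambda\,\theta_1^{k_1}\theta_2^{k_2}.\tag7$$
This bound does not depend on $z$.

**Step 4: summing over $x,S_1,S_2$.** Fix $T$ and $(m_0,m_1,m_2)$. Let $Q$ be the sum of $\Lambda\theta_1^{k_1}\theta_2^{k_2}$ over all triples $(x,S_1,S_2)$ compatible with $T$ and having these sizes. We claim that
$$Q\le24n,\qquad Q\le48(n-m_a)^2\quad(a=1,2).\tag8$$

A triple has one of three types: $S_1=\emptyset$, $S_2=\emptyset$, or neither. It singles out the oriented edge by which the path from $\hat S_1$ to $\hat S_2$ leaves $\hat S_1$.

The type and this edge determine $x$ and two rooted trees $T_1,T_2$. These are the components left by deleting that edge or, in the third type, by deleting $x$, which then has degree two. Each $\hat S_a$ is a connected subset of $T_a$ containing its root, with $k_a$ boundary edges in $T_a$. Lemma 5(iii) gives
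$$\sum\theta_1^{k_1}\theta_2^{k_2}\le3\cdot2n\cdot2\cdot2=24n,$$
which proves the first bound.

For the second bound, take $a=1$ by symmetry and put $m=n-m_1$. If $m\ge n/2$, the first bound suffices. Otherwise use
$$\Lambda\le\theta_1+\sum_{i\notin\hat S_1}\nu_i.$$
The term $\theta_1$ contributes at most $24n\theta_1\le24$. For fixed $i$, we sum over the triples with $i\notin\hat S_1$ as follows.

* The component $A$ of $T\setminus\hat S_1$ containing $i$ is a branch of size at most $m$. By Lemma 5(ii), there are at most $m$ choices.
* The set $\hat S_1$ contains the vertex adjacent to $A$ and has $k_1$ boundary edges in $T\setminus A$. Summing $\theta_1^{k_1}$ over $\hat S_1$ gives at most $2$.
* There are at most $m$ choices of the oriented edge, and three types.
* Summing $\theta_2^{k_2}$ over $\hat S_2$ gives at most $2$.

The product is $12m^2$. Since $\sum_i\nu_i=1$, this proves (8).

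Let $m',m''$ be the two smaller numbers among $m_0,m_1,m_2$. The largest is at least $n/3$, so
$$a_{m_0}a_{m_1}a_{m_2}\le3^6K^{-1}a_n(m'm'')^{-6}.$$
Moreover,
$$m_1m_2\min(m_0,m_1)\min(m_0,m_2)\,Q\le Cn(m'm'')^4 .$$
If $m_0$ is largest, this follows from the first bound in (8). If $m_a$ is largest, $a\in\{1,2\}$, use the second bound with $m_a\le n$ and $n-m_a\le m'+m''$.

Each pair $(m',m'')$ arises from boundedly many triples of sizes. Summing (7) gives
$$\sum_{x\in B}|\mathcal E_x|\le CK^{-1}n\,a_n\tau_B .$$
Choose $x$ with $|\mathcal E_x|\le CK^{-1}a_n\tau_B$. For large $K$, (5) and (6) now give $(A_n)$.

**Step 5: proof of $(B_n)$.** Consider a term of (2) with $W=B$ and $S\ne\emptyset$. Put $R=B\setminus S$. Let $A$ be the smaller of $S$ and $R$, and let $m=|A|$. Then
$$\|(u_1)_{SS}\|_{\rm tr}\|(u_2)_{RR}\|_{\rm tr}\le2\nu(A).$$
A rank-one matrix on $R$ dominated by $S$ has trace norm at most $\frac12w(S,R)$. By Lemma 5(i) and $(A_{|R|})$, the term is at most
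$$4m\,a_ma_{n-m}\,\nu(A)\,\tau_S\tau_Rw(S,R).$$
The last three factors form the sum of $w^T$ over the trees having $A$ as a branch. By Lemma 5(ii), all these terms together are at most
$$8\tau_B\sum_{m\le n/2}m\,a_ma_{n-m}\le CK^{-1}a_n\tau_B.$$
The term $S=\emptyset$ is bounded by $(A_n)$. This gives $(B_n)$ for large $K$ and completes the induction. ∎

## 3. The skeleton expansion

In this section $L\le\infty$. A vertex $\xi=(x,\mathbf y,\sigma,\sigma')$ has slots at $(x,\sigma)$ and $(x+\mathbf y,\sigma')$. It is integrated with $d\xi=\frac12\sum_{\sigma,\sigma'}dx\,v(d\mathbf y)$. For a bounded kernel $G\in L^2$ and vertices indexed by $B=\{1,\dots,n\}$, put
$$M_{hh'}=\delta_{\sigma_h\sigma_{h'}}G(x_h-x_{h'}).$$

The skeleton self-energy is the antiperiodic measure $\Sigma_\lambda[G]=\sum_{n\ge1}\Sigma^{(n)}$, where
$$\Sigma^{(n)}=\frac{(-\lambda)^n}{2\,n!}\int'\sum_{h,h':\ \sigma_h=\sigma_{h'}}\frac{\partial\Phi_B}{\partial M_{hh'}}\;\delta_{x_{h'}-x_h}\;d\xi_1\cdots d\xi_n .$$
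The prime fixes the position $x$ of the first vertex at the origin. The Hartree–Fock term $\Sigma^{(1)}$ has bounded support contained in $\{x_0=0\}$.

For $S_{2m}$, add a set $O$ of $m$ external slots, the $j$-th having its row at $x_j$ and its column at $y_j$. Let $\Phi_{B,O}$ be the signed sum over permutations of all slots such that $\operatorname{out}(A)\ge2$ for every nonempty $A\subset B$. Define
$$S_{2m}[G]=\sum_{n\ge0}\frac{(-\lambda)^n}{n!}\int\Phi_{B,O}\,d\xi_1\cdots d\xi_n .$$

We use the classical skeleton identities [LW]. As *formal power series* in $\lambda$, the Feynman expansions satisfy
$$G=G_0-G_0*\Sigma_\lambda[G]*G,\qquad S_{2m}=S_{2m}[G].\tag9$$
These only regroup the finitely many graphs of each order. Every graph without vacuum components arises uniquely by inserting two-point graphs into the lines of a graph without such insertions. A two-point graph is a chain of one-particle irreducible pieces. Closing a piece without insertions gives a skeleton with one distinguished arc.

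Write $\|\Sigma\|$ for total variation and $\|\Sigma\|_\omega=\int\omega\,d|\Sigma|$. We use the weights
$$\omega_1=1+|x|,\qquad\omega_2=1+|\mathbf x|^2,\qquad\omega_*=(1+|x|)^2+|\mathbf x|^2\log(1+|\mathbf x|).$$
Each satisfies $\omega(x_1+\dots+x_N)\le CN^3\max_i\omega(x_i)$.

**Proposition 6.** *There is an absolute $c_0>0$ such that, for bounded $G$ with $|\lambda|\,\|v\|\,\|G\|_2^2<c_0$, the series above converge and are holomorphic in $(\lambda,G)$. On this domain:*

*(a) $\|\Sigma_\lambda[G]-\Sigma_\lambda[G']\|\le C|\lambda|\,\|G-G'\|_\infty$ and $\|\partial_\lambda\Sigma_\lambda[G]\|\le C\|G\|_\infty$.*

*(b) For each of the three weights, $\|\Sigma_\lambda[G]-\Sigma^{(1)}\|_\omega\le C\lambda^2\int\omega|G|^3$.*

*(c) $|S_{2m}[G]|\le C_m(1+\|G\|_\infty)^{C_m}$.*

*(d) The integral in Theorem 1(c), computed from $G$ and $S_4[G]$, is at most $C\|G\|_2^2$.*

*Proof.* Put $g=\|G\|_2^2$. Integrating $w_{ij}$ over the position of one endpoint gives at most $8g$. By Cayley's formula,
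$$\frac1{n!}\int'\tau_B\,|d\xi|\le(C_1\|v\|)^ng^{n-1},\tag{10}$$
with $C_1$ absolute. For entries $\alpha,\gamma$ of $M$, Theorem 3 gives
$$|\partial_\alpha\partial_\gamma\Phi_B|\le2a_n\tau_B.\tag{11}$$

(a) There are $4n^2$ entries, and $(2n-1)\partial_\alpha\Phi_B=\sum_\gamma M_\gamma\partial_\alpha\partial_\gamma\Phi_B$. Hence
$$\|\Sigma^{(n)}\|\le(C_2|\lambda|\|v\|)^ng^{n-1}\|G\|_\infty,$$
with $C_2$ absolute. Its derivative in a direction $G'$ obeys the same bound with $\|G'\|_\infty$ as the last factor. Summing over $n$ gives (a), and the convergence and holomorphy of $\Sigma_\lambda$.

(b) Let $n\ge2$. Set the entries of $M$ to zero one at a time, in increasing order of modulus. Let $M^\gamma$ be the matrix just after entry $\gamma$ has been removed. Since $\partial_\alpha\Phi_B$ is affine in each entry and vanishes at $M=0$,
$$\partial_\alpha\Phi_B(M)=\sum_\gamma M_\gamma\,\partial_\alpha\partial_\gamma\Phi_B(M^\gamma).$$
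If a tree contributes to $\tau_B(M^\gamma)$, each of its edges has $w_{ij}\ge|M_\gamma|^2$. So (11) gives
$$|\partial_\alpha\Phi_B|\le8n^2a_n\sum_Tw^T\min_{ij\in T}w_{ij}^{1/2}.$$

For a given $T$, the displacement $x_{h'}-x_h$ is a sum of at most $n$ edge displacements and two vectors of bounded length. So its weight is at most $Cn^3\max_{ij\in T}\omega(x_i-x_j)$. Put the factor $w_{ij}^{1/2}$ on a maximizing edge. That edge integrates to at most $C\int\omega|G|^3$, and each of the other $n-2$ edges to at most $8g$. Summing over $T$ and $n$ proves (b).

(c) The term $n=0$ is a determinant of values of $G$. For $n\ge1$, first sum over the arcs from $O$ to $O$. This reduces the problem, with possibly smaller $m$, to $M_{OO}=0$ and $m\ge2$.

Give the $j$-th external slot a second slot, making it a vertex $q_j$. Add further vertices $c_1,\dots,c_m$. On the $3m$ new slots, let $M$ be the permutation matrix of the two cycles
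$$c_1\to q_1\to c_2\to q_2\to\dots\to q_m\to c_1,\qquad c_1\to c_2\to\dots\to c_m\to c_1,$$
with no entries between old and new slots.

Take a permutation contributing to $\Phi_{B,O}$. We check that its extension is a skeleton. A set separating the $c_j$ is left by both new cycles. By complementation, it remains to consider nonempty sets $A$ containing no $c_j$. If $A$ meets $B$, then $\operatorname{out}(A)\ge\operatorname{out}(A\cap B)\ge2$, because each $q_j$ adds one new outgoing arc and removes at most one. If $A$ misses $B$, each $q_j\in A$ has two outgoing arcs.

The converse is immediate, so $\Phi_{B,O}=\pm\Phi_{B'}$, where $B'$ has $n+2m$ vertices. Bound this using (11) and homogeneity. Root each tree at $c_1$. Integrate the edge from each vertex of $B$ to its parent, and bound the remaining $2m-1$ edges in supremum norm. The $n$-th term is then at most
$$C_m(1+\|G\|_\infty)^{C_m}(C_3|\lambda|\|v\|g)^n,$$
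with $C_3$ absolute. This proves (c), and the convergence and holomorphy of $S_{2m}[G]$.

(d) After the subtraction, the term $n=0$ contributes at most $2g$. For $n\ge1$, (1) identifies $\Phi_{B,O}$ with $\Gamma_B$. So it is bounded by $a_n\tau_B$ times a sum of $(2n)^4$ products of four external factors $|G|$.

Two of these factors depend on $x$. Integrating over $x$ gives at most $g$, by Cauchy–Schwarz. Integrating the other two over a common translation of the vertices gives another $g$. Now use (10) and sum over $n$. ∎

## 4. Proof of Theorem 1

### 4.1 Bounds on dressed propagators

Let $C\beta\le L\le\infty$. Lift a measure $\Sigma$ to the centered period box, sharing boundary mass equally between identified faces. Its Fourier integral then defines $\hat\Sigma(k)$ for all real $k$.

Call a kernel *symmetric* if $\Sigma(x_0,-\mathbf x)=\overline{\Sigma(x_0,\mathbf x)}$. This implies $\hat\Sigma(-k_0,\mathbf k)=\overline{\hat\Sigma(k_0,\mathbf k)}$. For a small fixed $\delta>0$, let
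$$\mathcal B=\{\Sigma\text{ symmetric}:\ \|\Sigma\|_{\omega_1}\le\delta\}.$$
This set is complete in total variation.

For $\Sigma\in\mathcal B$, put
$$D=-ik_0+e+\chi\hat\Sigma,\qquad E=e+\chi\hat\Sigma(0,\cdot),\qquad\hat G_\Sigma=\chi/D,$$
with $G_\Sigma$ left-continuous in $x_0$. The function $E$ is real and within $C\delta$ of $e$ in $C^1$. Since $|\hat\Sigma(k)-\hat\Sigma(0,\mathbf k)|\le\delta|k_0|$,
$$|D|\ge\tfrac12|{-ik_0}+E|.\tag{12}$$
In particular $|D|\ge\pi/(2\beta)$ at Matsubara frequencies.

Cover a neighborhood of $\operatorname{supp}\chi$ by finitely many closed cubes, on each of which either $|e|$ or one $|\partial_je|$ is bounded below. Let $\mathcal K$ be their union. For small $\delta$, the same lower bounds hold for $E$. We obtain:

**(S)** For small $\varepsilon$, the set $\{\mathbf k\in\mathcal K:|E|\le\varepsilon\}$ is a union of boundedly many pieces. Each piece meets every line in some fixed coordinate direction in length at most $C\varepsilon$.

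In particular this set has volume at most $C\varepsilon$. Write $\int_k$ for the normalized frequency and momentum sum or integral over $\mathbf k\in\mathcal K$. For $L=\infty$ it follows that
$$\int_k\frac1{|D|^2}\le\frac C\beta\sum_{k_0}\frac1{|k_0|(1+|k_0|)}\le C\ell,\tag{13}$$
$$\int_k\frac1{|D|(1+|k_0|)}\le\frac C\beta\sum_{k_0}\frac{\log(1+1/|k_0|)}{1+|k_0|}\le C.\tag{14}$$
The same bounds hold for $L\ge C\beta$. Indeed, $|D|$ changes by at most a bounded factor over a momentum cell of side $2\pi/L$, and the cubes may be slightly enlarged.

**Lemma 7.** *For $\Sigma,\Sigma'\in\mathcal B$,*
$$\|G_\Sigma\|_2^2\le C\ell,\qquad\|G_\Sigma\|_\infty\le C,\qquad\|\omega_1G_\Sigma\|_\infty\le C\ell,\qquad\|G_\Sigma-G_{\Sigma'}\|_\infty\le C\ell\,\|\Sigma-\Sigma'\|.$$

*Proof.* The first bound is (13). The last follows from (13) and
$$\hat G_\Sigma-\hat G_{\Sigma'}=\hat G_\Sigma(\hat\Sigma'-\hat\Sigma)\hat G_{\Sigma'}.$$

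Let $\hat G_{\rm ref}=\chi/(1-ik_0)$. For $0<x_0\le\beta$, its kernel is $e^{-x_0}/(1+e^{-\beta})$ times the periodization of a rapidly decreasing function of $\mathbf x$. So $\omega_1G_{\rm ref}$ is uniformly bounded. The difference is
$$\hat G_\Sigma-\hat G_{\rm ref}=\frac{\chi\,(1-e-\chi\hat\Sigma)}{D\,(1-ik_0)},$$
and (14) gives the second bound.

The first difference quotients of this expression are $O(|D|^{-2})$, since $|D|$ is comparable at neighboring frequencies and momenta. For $L=\infty$, use derivatives in $\mathbf k$. Finally, a coordinate of period $P$ satisfies $|x_j|\le\frac P4|e^{2\pi ix_j/P}-1|$. Summation by parts and (13) give the third bound. ∎

### 4.2 Solving the Dyson equation

Let $\lambda$ be real with $|\lambda|\ell\le c$, and define $\mathcal F_\lambda(\Sigma)=\Sigma_\lambda[G_\Sigma]$. Since $v$ is real and even, $\mathcal F_\lambda$ preserves symmetry.

Lemma 7 gives $\int\omega_1|G_\Sigma|^3\le C\ell^2$. By Proposition 6,
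$$\|\mathcal F_\lambda(\Sigma)\|\le C|\lambda|,\qquad\|\mathcal F_\lambda(\Sigma)\|_{\omega_1}\le C(|\lambda|+\lambda^2\ell^2),\tag{15}$$
$$\|\mathcal F_\lambda(\Sigma)-\mathcal F_\lambda(\Sigma')\|\le C|\lambda|\ell\,\|\Sigma-\Sigma'\|.$$
For small $c$, the map $\mathcal F_\lambda$ is a contraction of $\mathcal B$ with constant $\frac12$. Its fixed point $\Sigma(\lambda)$ is Lipschitz in $\lambda$, with a uniform constant.

To reach complex $\lambda$, fix a real $\lambda_0$ as above. Consider all measures, symmetric or not, with $\|\Sigma-\Sigma(\lambda_0)\|\le1/(2\beta)$. On this ball $|D|$ is at least half its value at the center. So the unweighted bounds of Lemma 7 persist, and $G_\Sigma$ is holomorphic in $\Sigma$.

By Proposition 6(a), $\mathcal F_\lambda$ is a holomorphic contraction of this ball when $|\lambda-\lambda_0|<c'/\beta$. Its fixed point is holomorphic in $\lambda$ and agrees with $\Sigma(\lambda)$ for real $\lambda$ near $\lambda_0$. These local extensions agree on overlaps.

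After decreasing $c$, we have a holomorphic family $G(\lambda)=G_{\Sigma(\lambda)}$ on $\mathcal R$, with $\|G\|_2^2\le C\ell$ and $\|G\|_\infty\le C$. By Proposition 6, the functions $S_{2m}[G(\lambda)]$ are holomorphic on $\mathcal R$ and bounded uniformly in $L$.

### 4.3 Identification and the infinite-volume limit

The first equation in (9) has only one formal solution, because each order is determined by lower orders. So $G(\lambda)$ and $S_{2m}[G(\lambda)]$ have the Feynman expansions as their Taylor series at $0$.

For finite $L$, the true Schwinger functions are quotients of entire functions of $\lambda$, and have the same Taylor series. By the identity theorem they equal $S_{2m}[G(\lambda)]$ throughout $\mathcal R$.

In particular, $\mathcal Z_L'/\mathcal Z_L=-\beta\langle V\rangle$ is an integral of $S_4$ and has no pole in $\mathcal R$. So $\mathcal Z_L$ has no zero there.

The finite-volume free propagator is the periodization of a kernel that is bounded and rapidly decreasing in $\mathbf x$. Hence each Feynman graph converges to its infinite-volume value. By Vitali's theorem, the Schwinger functions converge locally uniformly on $\mathcal R$ to those constructed with $L=\infty$. Integrating $L^{-d}\langle V\rangle$ in $\lambda$ completes the proof of (a).

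Part (b) follows from (15) and the implicit function theorem. Part (c) is Proposition 6(d). ∎

## 5. Proof of Theorem 2

Now $L=\infty$, and the curvature assumption holds. By Proposition 6(b), we need weighted $L^3$ bounds on $G$. We begin with a stationary phase estimate that requires barely more than two derivatives.

**Lemma 8.** *Let $\varphi$ be a real $C^2$ function on a closed disc in $\mathbb R^2$ of radius at most $1$. Suppose that $\nabla\varphi$ is bi-Lipschitz with constant $A$. Suppose also that the Hessian has a modulus of continuity $\varpi$ with $\int_0^2\varpi(t)\,dt/t\le A$. Then, for $b\in C^1$ supported in the interior and $R\ge1$,*
$$\Big|\int b\,e^{iR\varphi}\Big|\le C_A\|b\|_{C^1}R^{-1}.$$

*Proof.* Normalize $\|b\|_{C^1}=1$. Put $g=\nabla\varphi$ and let $u_0$ minimize $|g|$. Then $|u-u_0|\le2A|g(u)|$.

Let $\eta$ be a smooth function of $R^{1/2}g$, equal to $0$ for $|g|\le R^{-1/2}$ and to $1$ for $|g|\ge2R^{-1/2}$. The set where $\eta\ne1$ has area $O(1/R)$. Integration by parts gives
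$$\int b\eta\,e^{iR\varphi}=\frac iR\int e^{iR\varphi}\operatorname{div}\Big(b\eta\frac g{|g|^2}\Big).$$
We show that the last integral is bounded.

Derivatives falling on $b$ or $\eta$ contribute $O(1)$. The remaining amplitude is $b\eta\,N(\varphi''(u),g)$, where
$$N(Y,g)=\frac{\operatorname{tr}Y}{|g|^2}-\frac{2\,g\cdot Yg}{|g|^4}.$$
Replacing $\varphi''(u)$ by $\varphi''(u_0)$ costs at most $C\int\varpi(|u-u_0|)\,|u-u_0|^{-2}du\le C$. The new amplitude is $C^1$. A second integration by parts bounds its contribution by
$$\frac CR\int_{|g|\ge R^{-1/2}}\big(|g|^{-3}+|g|^{-4}\big)\,du\le C.\qquad∎$$

**Proposition 9.** *If $\delta$ is small, $\Sigma$ is symmetric and $\|\Sigma\|_{\omega_*}\le\delta$, then $G=G_\Sigma$ satisfies*
$$\int\omega_1|G|^3\le C,\qquad\int\omega_2|G|^3\le C\ell,\qquad\int\omega_*|G|^3\le C\ell^2 .$$

*Proof.* The first and second derivatives of $D$ are bounded on $\mathbb R\times\mathcal K$. Fix a small $\varepsilon_0$, and take $\delta\ll\varepsilon_0$.

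Choose a smooth $\zeta$ on $\mathbb C$, supported in $\frac12\le|z|\le2$, with $\sum_{j\in\mathbb Z}\zeta(2^jz)=1$ for $z\ne0$. Decompose
$$G=G_{\rm uv}+\sum_\varepsilon G_\varepsilon,\qquad\hat G_\varepsilon=\chi\,\zeta(D/\varepsilon)/D,\qquad\varepsilon=2^{-j}\varepsilon_0,\ j\ge0.$$
By (12), only $\varepsilon\ge\pi/(4\beta)$ occurs. On the support of $\hat G_\varepsilon$ we have $|k_0|,|E|\le4\varepsilon$ and $\chi=1$.

*A local $L^2$ bound.* Suppose that $\hat f$ is supported in the set described in (S). Split $\hat f$ into its pieces. For a piece with direction $j$, Cauchy–Schwarz in $k_j$ and Plancherel in the other variables show that the integral of its squared kernel over any hyperplane $x_j=\text{const}$ is at most $C\varepsilon\|f\|_2^2$. Hence
$$\int_{|\mathbf x|\le\rho}|f|^2\le C\varepsilon\rho\|f\|_2^2\qquad(\rho\ge1).$$

Apply this to $\hat G_\varepsilon$, to $\varepsilon^2\partial_{k_j}^2\hat G_\varepsilon$, and to $\varepsilon^2$ times its second difference quotient in $k_0$. Each is $O(1/\varepsilon)$ on a set of measure $O(\varepsilon^2)$. We obtain
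$$\int_{|\mathbf x|\le\rho}(1+\varepsilon|x|)^4|G_\varepsilon|^2\,dx\le C\varepsilon\rho.\tag{16}$$

*A pointwise bound.* We claim that
$$|G_\varepsilon(x)|\le\frac{C\varepsilon}{1+|\mathbf x|}.\tag{17}$$
For $|\mathbf x|\le2$ this follows from the size of the support. Assume $|\mathbf x|>2$.

Near $F$, the function $E$ is within $C\delta$ of $e$ in $C^2$. Its Hessian has the concave modulus of continuity
$$\varpi(t)=Ct+C\int|\mathbf y|^2\min(1,t|\mathbf y|)\,d|\Sigma|(y).$$
The logarithm in $\omega_*$ ensures that $\int_0^2\varpi(t)\,dt/t\le C$.

Use a fixed partition of unity subordinate to small patches around $F$. In each patch choose orthonormal coordinates $(u,u',k_\perp)$. Here $k_\perp$ is normal to $F$ at the center, and $u\in\mathbb R^2$ spans two principal directions with nonzero curvature.

The level sets $E=t$, for $|t|\le4\varepsilon_0$, are graphs $k_\perp=h_t(u,u')$. The gradient of $h_t$ is small. Its Hessian in $u$ is close to a fixed invertible matrix and has modulus of continuity $C\varpi$.

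On such a level set,
$$D=-ik_0+t+\big(\hat\Sigma(k_0,\mathbf k)-\hat\Sigma(0,\mathbf k)\big),$$
and the last term has $\mathbf k$-gradient $O(|k_0|)=O(\varepsilon)$. So $\varepsilon\hat G_\varepsilon$ is uniformly $C^1$ in $(u,u')$. The same holds for the Jacobian $|\partial_\perp E|^{-1}$.

If $|x_\perp|\ge|\mathbf x|/2$, apply Lemma 8 in $u$ with $R=|x_\perp|$. Otherwise the phase has gradient at least $|\mathbf x|/2$ in $(u,u')$, and we integrate by parts once. In both cases the integral of $\hat G_\varepsilon e^{i\mathbf k\cdot\mathbf x}$ over the level set is $O(\varepsilon^{-1}|\mathbf x|^{-1})$. The integral over $t$ and the normalized sum over $k_0$ each give a factor $O(\varepsilon)$. This proves (17).

*Summation.* For dyadic $1\le\rho\le r$, let
$$\Omega_{r,\rho}=\{r\le1+|x|<2r,\ \ \rho\le1+|\mathbf x|<2\rho\}.$$
By (16) and (17),
$$\int_{\Omega_{r,\rho}}|G_\varepsilon|^3\le C\varepsilon^2(1+\varepsilon r)^{-4}.$$
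Minkowski's inequality, summed over $\varepsilon\ge\pi/(4\beta)$, gives
$$\int_{\Omega_{r,\rho}}|G-G_{\rm uv}|^3\le Cr^{-2}\min(1,\beta/r)^2 .$$
On $\Omega_{r,\rho}$ the three weights are $O(r)$, $O(\rho^2)$ and $O(r^2+\rho^2\log2\rho)$. Summing over $\rho$ and $r$ gives $C$, $C\ell$ and $C\ell^2$ respectively.

Finally, $G_{\rm uv}$ is bounded, by Lemma 7 and (17). Its Fourier transform and the first two derivatives of that transform are $O((1+|k_0|)^{-1})$. Hence $\int(1+|x|)^4|G_{\rm uv}|^2\le C$, and so $\int\omega_*|G_{\rm uv}|^3\le C$. ∎

**Completion of the proof.** Propositions 6(b) and 9 show that, for symmetric $\Sigma$ with $\|\Sigma\|_{\omega_*}\le\delta$,
$$\|\mathcal F_\lambda(\Sigma)\|_{\omega_*}\le C(|\lambda|+\lambda^2\ell^2)\le\delta .$$
So $\mathcal F_\lambda$ preserves this closed subset of $\mathcal B$, and its fixed point lies in it. The same propositions then give
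$$\|\Sigma-\Sigma^{(1)}\|_{\omega_1}\le C\lambda^2,\qquad\|\Sigma-\Sigma^{(1)}\|_{\omega_2}\le C\lambda^2\ell,\qquad\|\Sigma-\Sigma^{(1)}\|_{\omega_*}\le C\lambda^2\ell^2 .$$
The function $\hat\Sigma^{(1)}$ is independent of $k_0$ and is $O(|\lambda|)$ in $C^2$. The derivative bounds of Theorem 2 follow.

Define $Z(\mathbf k)^{-1}=1+i\partial_{k_0}\hat\Sigma(0,\mathbf k)$. This is real by symmetry, and equals $1+O(\lambda^2)$. Where $\chi=1$, Taylor's formula gives
$$D=-ik_0/Z+E+O(\lambda^2\ell^2k_0^2).$$
Both $D$ and $-ik_0/Z+E$ have modulus at least $|k_0|/2$. Taking reciprocals gives the stated form of $\hat G$. ∎

**Remark.** Salmhofer's original formulation uses skeleton graphs with free propagators. That is the case $G=G_0$ of Propositions 6 and 9. The series then converge in the full complex disc $|\lambda|\log\beta<c$, with the same bounds on the first two derivatives.
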